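\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\sn}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}

\title{Conformal invariance of the large deviations\\ of self-avoiding loops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical measure on self-avoiding loops of the hexagonal lattice is conjectured to converge to Werner's conformally invariant measure. We prove that its large deviations are conformally invariant. In finitely connected planar domains, and on closed surfaces glued from equilateral triangles, the mass of a long homotopy class is $\exp\{-(3\pi/8+o(1))\Ext\}$, where $\Ext$ is its extremal length. Here the mesh tends to zero first, and the number of strands per lattice spacing tends to zero next. The main step is that the surface tension of mutually avoiding critical walks is asymptotically isotropic and quadratic, with the constant predicted by the Coulomb gas method.
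\end{abstract}

\section{Introduction}

Our purpose is to show that critical self-avoiding loops on the hexagonal lattice detect the conformal structure of the surface on which they are drawn. Werner \cite{W} constructed a measure $\mu$ on the simple loops of every Riemann surface, and characterized it by conformal restriction. It is conjectured \cite{LSW,W} that a multiple of $\mu$ is the scaling limit of the critical lattice measure. The central difficulty is to find conformal invariance in the lattice model. We will establish it on the exponential scale, for the masses of long homotopy classes.

We begin with the definitions. A \emph{surface} $S$ will be one of the following:
\begin{itemize}
\item A bounded planar domain whose boundary consists of finitely many disjoint Jordan curves. We draw on the plane the triangular lattice of mesh $\delta$.
\item A closed oriented surface glued from finitely many unit equilateral triangles, with its natural conformal structure. For $1/\delta\in\mathbb N$, we subdivide it into triangles of side $\delta$.
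\end{itemize}
Walks and loops go from triangle to triangle through the midpoints of edges, and visit each triangle at most once. They are thus self-avoiding paths on the dual hexagonal lattice. A collection $\omega$ of disjoint walks or loops that visits $|\omega|$ triangles has weight $x^{|\omega|}$, where
$$x=\frac1{2\cos(\pi/8)}=\frac1{\sqrt{2+\sqrt2}}$$
is the critical value \cite{DS}. For a non-trivial free homotopy class $\gamma$ of simple loops in $S$, let $\mu^\delta_S(\gamma)$ be the total weight of the lattice loops in $S$ that belong to $\gamma$.

The extremal length $\Ext_S(\gamma)$ is the infimum of the ratio circumference/height over all flat cylinders that can be conformally embedded in $S$ with core curve in $\gamma$. Its square root is comparable to the length of the shortest loop in $\gamma$. Hence $\delta\sqrt{\Ext_S(\gamma)}$ measures the number of strands per lattice spacing that the class imposes.

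\begin{theorem}\label{T1}
For every surface $S$ and every $\eps>0$, there is $r_0>0$ with the following property. Let $\delta\to0$ along a sequence, and let $\gamma_\delta$ be classes such that $\delta\sqrt{\Ext_S(\gamma_\delta)}\to r\in(0,r_0)$. Then, for all small $\delta$,
$$\left|\frac{\log\mu_S^\delta(\gamma_\delta)}{\Ext_S(\gamma_\delta)}+\frac{3\pi}8\right|\le\eps .$$
\end{theorem}

Such classes exist as soon as $S$ has positive genus or at least four boundary components. Say that a homeomorphism $\Phi:S\to S'$ \emph{preserves large deviations} if
$$\log\mu^\delta_{S'}(\Phi(\gamma_\delta))\,/\,\log\mu^\delta_S(\gamma_\delta)\longrightarrow1$$
in the sense of Theorem \ref{T1}, that is, when $\delta\to0$ and then $r\to0$.

\begin{corollary}\label{C2}
Every conformal map between two surfaces preserves large deviations. Conversely, an orientation-preserving homeomorphism between closed surfaces of genus at least two that preserves large deviations is homotopic to a conformal map.
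\end{corollary}

These results have a local counterpart. A family of disjoint oriented walks is the set of level lines of a height function. Let $\sigma(s)$ be the cost per unit area of such families when the height function has average gradient $s\in\R^2$. The precise definition is (\ref{sigma}).

\begin{theorem}\label{T3}
As $s\to0$, uniformly in the direction of $s$,
$$\sigma(s)=\Big(\frac{3\pi}8+o(1)\Big)|s|^2 .$$
\end{theorem}

Some comments are in order:
\begin{itemize}
\item The constant is $\pi/\kappa$ with $\kappa=8/3$. The boundary exponent of $k$ disjoint SLE$_{8/3}$ curves is $k(3k+2)/8$, see \cite{W2}. Its value $5/8$ at $k=1$ appears in Werner's estimate $\exp\{-(5\pi/8)\Ext\}$ for the $\mu$-mass of the loops around a thin annulus. Its leading term $3k^2/8$ is what we find on the lattice.
\item Only the order $\exp(O(\delta^{-2}))$ of the masses in Theorem \ref{T1} is obvious. The result says that the orientation of the lattice and the Euclidean metric both disappear from the rate.
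\item It is suggested in \cite[Section 6.3]{W} that masses of topological classes could be used to describe moduli. Corollary \ref{C2} does this directly for the lattice measure.
\item We do not prove the convergence of $\mu^\delta$ to a multiple of $\mu$. That conjecture concerns a fixed class as $\delta\to0$, whereas our classes have about $r/\delta$ strands. It remains open.
\end{itemize}

Section \ref{s2} discusses earlier work and recalls the facts that we use. In Section \ref{s3}, we define the surface tension and reduce Theorem \ref{T3} to an estimate for tilted cylinders. This estimate is proved in Sections \ref{s4} and \ref{s5}. Theorem \ref{T1} and its corollary are derived in Section \ref{s6}.

\section{Further motivation and background}\label{s2}

{\bf Predictions.}
The Coulomb gas method \cite{N1,DuS} assumes that the height function of the loop $O(n)$ model becomes Gaussian at large scales, and predicts its stiffness. Theorem \ref{T3} is this prediction for $n=0$, at the level of free energies. The model was solved by the Bethe ansatz in \cite{Ba,BB,WBN}, and the predicted stiffness was recovered for the standard cylinders. These computations assume that the Bethe equations have a solution of a certain form and that it gives the largest eigenvalue. We will prove both statements, and we will need them for cylinders of arbitrary tilt.

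The method of following a solution from a point where it can be identified goes back to Yang and Yang \cite{YY}. For the six-vertex model, see \cite{DKKMT}, and \cite{BO} where the roots are complex. Here the path will lead from free fermions to self-avoiding walks through three different models. It passes through the loop $O(2)$ model, whose relation to a fused six-vertex model is known \cite{YB}. The passage from local to global estimates follows the pattern of the variational principle of \cite{CKP}.

\medbreak
{\bf Rigorous results.}
Duminil-Copin and Smirnov \cite{DS} determined the critical weight. Several critical exponents have been obtained recently, among them the strip-crossing exponent $1/4$, the diameter exponent $3/4$ and nesting exponents \cite{O1,O2,O3}. To our knowledge, no conformally invariant asymptotic formula had been proved for $\mu^\delta_S$ in general domains.

Of these results we only need the following. Summing the relation of \cite[Lemma 1]{DS} over a convex union of triangles gives
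\begin{equation}\label{DCS}
\sum_\omega x^{|\omega|}\cos(3W(\omega)/8)=1 .
\end{equation}
The sum runs over the non-empty walks from a given boundary midpoint to the boundary, and $W(\omega)\in[-\pi,\pi]$ is the total turning.

\medbreak
{\bf Extremal length.}
Let $S'$ be a compact Riemann surface, possibly with analytic boundary, and put $\ell=\sqrt{\Ext_{S'}(\gamma)}$. By the theorem of Jenkins and Strebel \cite{St}, there is a holomorphic quadratic differential $q$, real on the boundary and with $\int|q|=1$, that turns $S'$ minus finitely many horizontal arcs into a flat cylinder. This cylinder has circumference $\ell$, height $1/\ell$ and core curve in $\gamma$. Moreover \cite[\S24]{St},
\begin{equation}\label{width}
\int_c|\re\sqrt q\,|\ge\ell\qquad\hbox{for every loop }c\in\gamma .
\end{equation}
As $\gamma$ varies, $q$ stays in a compact subset of a finite-dimensional space.

\section{Families of walks: Surface tension}\label{s3}

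Unless a mesh is specified, triangles have side one. We write $|U|$ for the area of $U$, and $C$ for constants that may change from line to line.

\subsection{Definition and two general bounds}

A \emph{height function} is an integer-valued function on the vertices that changes by at most one along each edge. We extend it affinely to each triangle. Its half-integer level lines are disjoint walks and loops, which we orient with the higher side on the right. In a simply connected region, a \emph{family} is a collection of disjoint oriented walks from the boundary to the boundary. Families correspond to height functions without closed level lines, modulo constants.

A \emph{box} $R_N$ of side $N$ is a rhombus made of $2N^2$ triangles. We fix one of its three possible orientations. Every cosine in (\ref{DCS}) is at least $\cos(3\pi/8)$, and a box has $4N$ boundary midpoints. Dropping the mutual avoidance, we see that
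\begin{equation}\label{CN}
\hbox{the total weight of all families in $R_N$ is at most $C^N$.}
\end{equation}
Let $Z_N(s,\eta)$ be the total weight of the families in $R_N$ for which $h(z)-s\cdot z$ has oscillation at most $\eta N$. We define
\begin{equation}\label{sigma}
\sigma(s)=-\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac{\log Z_N(s,\eta)}{|R_N|},\qquad
\Pi(v)=\sup_s\,(v\cdot s-\sigma(s)).
\end{equation}
By (\ref{CN}), $\sigma\ge0$. Also $\sigma(0)=0$, and $\sigma(s)=\infty$ for large $s$. Hence $\Pi$ is finite and non-negative, and $\Pi(0)=0$.

\begin{lemma}\label{upper}
Let $U$ be a parallelogram, and let $U_N$ be simply connected lattice approximations of $NU$, at bounded distance from it. Then
$$\limsup_{N\to\infty}\frac1{N^2}\log\sum_{\omega\ {\rm family\ in}\ U_N}x^{|\omega|}\exp\Big(\int_{U_N}v\cdot\nabla h\Big)\le|U|\,\Pi(v).$$
\end{lemma}

\noindent{\bf Proof.}
Modulo constants, the functions $h(N\cdot)/N$ are uniformly Lipschitz. Fix $\eta>0$. By compactness, it is enough to show that each Lipschitz function $H$ has a uniform neighborhood that contributes at most $\exp\{N^2(|U|\Pi(v)+C\eta)\}$.

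At a point where $H$ is differentiable with gradient $s$, choose $\eta'\le\eta$ such that
$$\limsup_n |R_n|^{-1}\log Z_n(s,\eta')<\Pi(v)-v\cdot s+\eta .$$
On every small rhombus centered at this point, the oscillation of $H(z)-s\cdot z$ is at most $\eta'/2$ times the side. By the theorems of Rademacher and Vitali, finitely many disjoint such rhombi cover $U$ up to an area $\eta$.

If $h(N\cdot)/N$ is close enough to $H$, the restriction of $\omega$ to each corresponding box $R_n$ is counted in $Z_n(s,\eta')$. By Stokes' formula, $\int_{R_n}v\cdot\nabla h\le(v\cdot s+C\eta)|R_n|$. Each of the $O(\eta N^2)$ remaining triangles has seven possible states and contributes a bounded factor. \qed

\medbreak
For lower bounds, we insert random families into a deterministic configuration. Consider a region of finite area with a lattice of mesh $\delta\to0$, and a reference collection of disjoint walks and loops in it. Fix a small $\eta$, and finitely many disjoint squares $Q$ that cover the region up to an area $\eta$. Assume that in each $Q$, the reference collection consists of the level lines of $[Y]$. Here $[\,\cdot\,]$ is a nearest integer, and $Y$ satisfies
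$$|\delta\nabla Y-s_Q|\le\eta/2\quad\hbox{for a fixed vector $s_Q$ with }|s_Q|\le1/4 .$$
Choose $N=N_Q\ge1/\eta$, independent of $\delta$, with $\log Z_N(s_Q,\eta)\ge-(\sigma(s_Q)+\eta)|R_N|$. Pack $Q$ with boxes $R^+$ of side $N+2\lceil8\eta N\rceil$, and let $R\subset R^+$ be the concentric box of side $N$.

\begin{lemma}\label{lower}
Every family counted in $Z_N(s_Q,\eta)$ can be inserted in $R$ by changing the height function in the interior of $R^+$ only.

Do this in all boxes and in all possible ways. Then erase some of the walks and loops according to any rule, and possibly forget the orientations. For small $\delta$, the distinct configurations obtained have total weight at least
$$\exp\Big\{-\delta^{-2}\Big(\sum_Q|Q|\,\sigma(s_Q)+C\eta\Big)\Big\},$$
where $C$ depends only on the area of the region.
\end{lemma}

\noindent{\bf Proof.}
After adding an integer to the height function $h$ of the family, we have $|h-Y|\le\eta N+1/2$ on $R$. Vertices $z\in R$ and $z'\in\partial R^+$ are at graph distance $n\ge8\eta N$, so that
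$$|h(z)-[Y(z')]|\le\eta N+1+n/2\le n .$$
The function equal to $h$ on $R$ and to $[Y]$ on $\partial R^+$ is therefore $1$-Lipschitz for the graph distance. Its maximal $1$-Lipschitz extension is a height function on $R^+$.

There are at most $C\eta\delta^{-2}$ triangles outside the boxes $R$, and the sum of the sides of these boxes is also at most $C\eta\delta^{-2}$. In each $R$, the inserted family consists of the trace of the final configuration $\omega$, suitably oriented, and of a family that has been erased. By (\ref{CN}), the choices that lead to a given $\omega$ have total weight at most $x^{|\omega|}\exp(C\eta\delta^{-2})$. The total weight of all choices is $\prod_R Z_N(s_Q,\eta)$. \qed

\begin{lemma}\label{convex}
The function $\sigma$ is convex on $\{|s|\le1/4\}$. Moreover $\sigma(s)\ge m\sigma(s/m)$ for all $s$ and all integers $m\ge1$.
\end{lemma}

\noindent{\bf Proof.}
Let $s=(1-t)s_0+ts_1$ and $\eps>0$. On the unit rhombus, take a function $H$ within $\eps$ of $s\cdot z$ that has gradients $s_0$ and $s_1$ on alternating thin strips, with area proportions within $\eps$ of $1-t$ and $t$. Apply Lemma \ref{lower} to $Y=H/\delta$ and erase all loops. Before the erasure, the height function is within $\eps/\delta+O(1)$ of the affine function. This remains true afterwards, because an affine function takes its extreme values over the inside of a loop on the loop itself. We obtain a lower bound on $Z_{1/\delta}(s,3\eps)$, which gives convexity as $\eta$ and $\eps$ tend to $0$.

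For the second claim, sort the level lines by their level modulo $m$. This splits a family into $m$ families, with height functions $\lfloor(h+j)/m\rfloor$ for $0\le j<m$. Hence $Z_N(s,\eta)\le Z_N(s/m,\eta)^m$ for large $N$. \qed

\subsection{Reduction to cylinders}

Let the edges of the lattice have the directions $i$ and $e^{\pm i\pi/6}$. Fix a rational $p\in(0,1)$, and put
$$\zeta=pe^{i\pi/6}+(1-p)e^{-i\pi/6},\qquad \mathbf e=\zeta/|\zeta| .$$
Below, $d>0$ is rational and $N\to\infty$ along suitably divisible integers. Consider on the torus $\C/(N\zeta\Z+im\Z)$ the collections of disjoint oriented non-contractible loops whose height increases by $k=dN$ along the period $N\zeta$. Let $V_{N,k}(m)$ be their total weight. We will see in Section \ref{s4} that $V_{N,k}(m)$ is the trace of the $m$-th power of a matrix of size at most $3^N$. Let $\Lambda_{N,k}$ be its spectral radius.

\begin{proposition}\label{cyl}
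For small $d$, the limit
$$f(d)=-\lim_{N\to\infty}\frac{\log\Lambda_{N,dN}}{N\re\zeta}$$
exists, and $f(d)=(3\pi/8+o(1))\,d^2/|\zeta|^2$ as $d\to0$.
\end{proposition}

Whenever $f(d)$ exists, it can be compared with $\sigma$. Cut the torus with $m=jN$ into $j$ parallelograms, and note that the average of $\mathbf e\cdot\nabla h$ over the torus is $d/|\zeta|$. Letting $j\to\infty$ and applying Lemma \ref{upper}, we get
\begin{equation}\label{cmp1}
f(d)\ge td/|\zeta|-\Pi(t\mathbf e)\qquad(t\in\R).
\end{equation}
Taking $t=0$, and using also the configuration made of $k$ vertical loops, we see that
\begin{equation}\label{trivial}
0\le f(d)\le Cd .
\end{equation}
In the other direction, let $s$ be small, with $s\cdot\mathbf e>0$. Apply Lemma \ref{lower} on the torus with $m=N$, with all $s_Q=s$, and with a linear $Y$ that has integer periods and a gradient close to $s$. Erase the contractible loops. Since $V_{N,k}(N)\le3^N\Lambda_{N,k}^N$, this gives
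\begin{equation}\label{cmp2}
\sigma(s)\ge\liminf_{d\to|\zeta|\,s\cdot\mathbf e}f(d).
\end{equation}

\noindent{\bf Proof of Theorem \ref{T3}, assuming the proposition.}
Write $a=3\pi/8$ and fix a small $\eta$. The above also applies to the cylinders rotated by multiples of $\pi/3$. We can therefore use a finite set of directions $\mathbf e$ that is $\eta/2$-dense in the circle. By (\ref{cmp2}), there is $r_1\in(0,1/4)$ such that
\begin{equation}\label{low}
\sigma(s)\ge(1-\eta^2)a|s|^2\ \hbox{ for }|s|\le r_1,\qquad \sigma(s)\ge ar_1|s|/4\ \hbox{ for }|s|\ge r_1 .
\end{equation}
The second bound follows from the first and Lemma \ref{convex}, with $m=\lceil|s|/r_1\rceil$.

Take $t>0$ small, and $d/|\zeta|$ close to $t/2a$ in (\ref{cmp1}). For each of our directions we find an $s$ such that
$$t\mathbf e\cdot s-\sigma(s)\ge(1-2\eta^2)t^2/4a .$$
By (\ref{low}), this forces $|s-t\mathbf e/2a|\le C\eta t$, and therefore $\sigma(s)\le(1+C\eta)t^2/4a$. The convex hull of these finitely many points contains the circle of radius $(1-C\eta)t/2a$ around the origin. By convexity, $\sigma(s)\le(1+C\eta)a|s|^2$ for all small $s$. \qed

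\medbreak
Note that (\ref{low}) also gives
\begin{equation}\label{pressure}
\Pi(v)\le\Big(\frac2{3\pi}+o(1)\Big)|v|^2\qquad(v\to0).
\end{equation}

\section{Cylinders: The transfer matrix}\label{s4}

\subsection{A family of models}

Let $\nu\in[3/8,3/4]$, and write $\sn t=\sin(\nu t)$. Consider a row of $N$ unit rhombi with vertical sides, closed into a ring. The lower side of the $j$-th one is the vector $e^{i\psi_j}$, so that its upper left angle is $\theta_j=\pi/2+\psi_j$. A rhombus of angle $\theta$ receives Nienhuis' weights \cite{N2,Gl}:
$$\begin{array}{ll}
\hbox{empty}&\sn\theta\sn{\pi-\theta}+\sn{2\pi/3}\sn\pi,\\
\hbox{one strand joining opposite sides}&\sn\theta\sn{\pi-\theta},\\
\hbox{one arc around a corner of angle }\phi&\sn{2\pi/3}\sn{\pi-\phi},\\
\hbox{two arcs around the corners of angle }\phi\quad&\sn{2\pi/3-\phi}\sn{\pi-\phi}.
\end{array}$$
Here $\phi\in\{\theta,\pi-\theta\}$. All weights are positive when $|\psi_j|<\pi/6$. Strands cross the sides orthogonally. We orient them, and give a turn by an angle $\phi$ the additional factor $\exp\{i(1/2-2\nu/3)\phi\}$. The two orientations of a contractible loop then contribute $n=-2\cos(4\pi\nu/3)\in[0,2]$ in total. A non-contractible loop on a torus has total turning zero.

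Each side now carries a spin in $\{+,0,-\}$, where $+$ means that it is crossed upwards or to the right. Let $T$ be the transfer matrix of the row, restricted to total spin $k\in\{1,\dots,N-1\}$.

When $\nu=3/8$ and $\psi_j=\pm\pi/6$, each rhombus consists of two triangles and $n=0$. After division by the empty weight, each visited triangle has weight $x$, and two arcs in the same triangle have weight zero. If $pN$ of the signs are $+$, the normalized matrix is therefore the one announced before Proposition \ref{cyl}.

\begin{lemma}\label{PF}
If $|\psi_j|<\pi/6$ for all $j$, the spectral radius of $T$ is an algebraically simple eigenvalue.
\end{lemma}

\noindent{\bf Proof.}
We use the standard passage to link patterns. A link pattern joins some of the $N$ sites in pairs by disjoint arcs in the lower half-cylinder, joins $k$ other sites to infinity, and leaves the rest empty. A row acts on link patterns by a non-negative matrix $L$: closed loops receive the weight $n$, and joining two lines that come from infinity is forbidden.

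A row can leave the pattern unchanged, move an endpoint to an adjacent empty site, create an arc on two adjacent empty sites, or connect a line from infinity to an adjacent end of an arc. These moves close no loop, and they lead from any pattern to any other. So $L$ is primitive.

It remains to check that $L$ and $T$ have the same characteristic polynomial. Give each oriented strand an extra factor $y^j$, where $j$ is its net displacement to the right, in columns. Orient the $k$ lines upwards, and sum over the orientations of the arcs with their turning factors. This defines a linear map from link patterns to spins that intertwines $L(y)$ and $T(y)$. As $y\to\infty$, the dominant term has all arcs oriented to the right. This term gives a bijection between link patterns and spin configurations of total spin $k$, whose inverse is the cyclic matching of brackets. The map is thus invertible for large $y$. The characteristic polynomials agree for large $y$, hence for $y=1$. \qed

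\subsection{The Bethe ansatz}

The weights above are a form of the Izergin--Korepin solution of the Yang--Baxter equation \cite{WBN,IWWZ}. We recall the result of its algebraic Bethe ansatz, due to Tarasov \cite{Ta}. See also \cite[Section 4]{Li}, which covers our weights at $\nu=3/4$ as well.

Let $T_\tau$ be the matrix $T$ with an extra factor $\tau^{\rm spin}$ on one vertical side. Put $M=N-k$ and
$$e_c(X)=\frac{\sn{c+iX}}{\sn{c-iX}}=e^{2\pi i\vartheta_c(X)},\qquad
\vartheta_c(X)=\frac1\pi\arctan\big(\cot(\nu c)\tanh(\nu X)\big).$$
The Bethe equations for $X_1,\dots,X_M$ are
\begin{equation}\label{BE}
\prod_{j=1}^Ne_{\pi/3}(X_l-i\psi_j)=(-1)^{M-1}\tau\prod_{m=1}^M\frac{e_{2\pi/3}(X_l-X_m)}{e_{\pi/3}(X_l-X_m)} .
\end{equation}
If they hold, then $T_\tau\Psi=\Lambda\Psi$, where
\begin{align}
\Lambda={}&\prod_j\sn{\tfrac\pi2+\psi_j}\sn{\tfrac\pi2-\psi_j}\prod_l\frac{\sn{\frac\pi2+iX_l}\sn{\frac\pi2-iX_l}}{\sn{\frac\pi6+iX_l}\sn{\frac\pi6-iX_l}}\notag\\
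&+(-1)^M\sum_\pm\tau^{\mp1}\prod_j\sn{\tfrac\pi6\pm\psi_j}\sn{\tfrac\pi2\pm\psi_j}\prod_l\frac{\sn{\frac{5\pi}6\pm iX_l}}{\sn{\frac\pi6\pm iX_l}}.\label{EV}
\end{align}
The vector $\Psi$ may vanish, and we will only need the following information about it. Let $\Omega$ be the state with all spins $+$. Let $\mathsf B(X)$ be the operator of an open row with spin $0$ on its left side, spin $+$ on its right side, and angles $\theta_j=\pi/3+\psi_j+iX$. Then
\begin{equation}\label{vector}
\Psi=\mathsf B(X_1)\cdots\mathsf B(X_M)\Omega+\hbox{other terms}.
\end{equation}
Each other term is a product of row operators applied to $\Omega$. Its coefficient is a meromorphic function of $\nu$ and of the differences $X_l-X_m$, finite for generic differences, times at least one of the factors
\begin{equation}\label{factor}
\prod_j\sn{\pi/3-\psi_j-iX_l}\sn{2\pi/3-\psi_j-iX_l}.
\end{equation}

We will use (\ref{BE}) with $\tau=1$, in the logarithmic form
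\begin{equation}\label{logBE}
F(X_l)-\frac1N\sum_m\Theta(X_l-X_m)=t_l:=\frac{l-(M+1)/2}N ,
\end{equation}
where $F(X)=N^{-1}\sum_j\vartheta_{\pi/3}(X-i\psi_j)$ and $\Theta=\vartheta_{2\pi/3}-\vartheta_{\pi/3}$. The roots of (\ref{logBE}) are automatically distinct.

\subsection{Identification of the largest eigenvalue}

\begin{lemma}\label{anchor}
For $\nu=3/4$ and $\psi_j=0$, the system (\ref{logBE}) has a unique real solution. Its Jacobian is invertible, and (\ref{EV}) is the spectral radius of $T$.
\end{lemma}

\noindent{\bf Proof.}
Let $\beta\in[\pi/4,\pi/2]$. Consider the six-vertex model with weights $\sin(u+\beta)$, $\sin u$, $\sin\beta$ on a ring of $2N$ sites, where $u$ is replaced by $u+\pi/2-\beta$ at every second site. Its transfer matrices in the sector with $M$ reversed arrows commute, and they are primitive for $0<u<\pi/2$. The usual Bethe ansatz \cite{KBI}, with roots $v_l=\pi/4+iy_l$, proposes the eigenvalue
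\begin{align*}
\lambda(u)={}&(\sin(u+\beta)\cos u)^N\prod_l\frac{\sin(v_l-u+\beta)}{\sin(v_l-u)}\\
&+(\sin u\cos(u-\beta))^N\prod_l\frac{\sin(u-v_l+\beta)}{\sin(u-v_l)}.
\end{align*}
With $\varphi_c(y)=2\arctan(\cot c\,\tanh y)$, its equations are satisfied when
\begin{equation}\label{six}
N(\varphi_{\pi/4}+\varphi_{3\pi/4-\beta})(y_l)+\sum_m\varphi_\beta(y_l-y_m)=2\pi Nt_l .
\end{equation}
These are the critical point equations of a function on $\R^M$ with positive definite Hessian. Up to a constant, this function is at least
$$2\beta N\sum_l|y_l|+(\pi-2\beta)\sum_{l<m}|y_l-y_m|-\pi\sum_{l<m}|y_l-y_m|\ \ge\ 2\beta\sum_l|y_l| .$$
So (\ref{six}) has a unique real solution, which is analytic in $\beta$.

At the free fermion point $\beta=\pi/2$, the Bethe vector is $\det(e^{i\pi t_ln_m})$, where $n_1<\dots<n_M$ are the positions of the reversed arrows. It is a non-zero multiple of $\prod_{l<m}\sin(\pi(n_m-n_l)/2N)$, which is positive. Hence $\lambda(u)$ is the Perron eigenvalue for $\beta$ near $\pi/2$. By analyticity, this holds for all $\beta\in[\pi/4,\pi/2]$.

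Now take $\beta=\pi/4$. The parameters of neighboring sites differ by $\beta$, and the fusion procedure \cite{KR} applies. It says, first, that the states that are symmetric in each of $N$ suitable consecutive pairs of sites form an invariant subspace $(\C^3)^{\otimes N}$. Second, if $\mathsf t(u)$ is the transfer matrix on this subspace divided by $\sin^N(u+\beta)$, then
\begin{equation}\label{fusion}
\mathsf t(u)\,\mathsf t(u-\beta)-(\sin(u+2\beta)\sin(u-\beta))^N
\end{equation}
is the transfer matrix of the spin-one model of Zamolodchikov and Fateev. Up to a positive diagonal change of basis, and up to the obvious symmetries, its weights are as follows (we list the horizontal and the vertical spin, before and after the vertex):
$$\begin{array}{llll}
++\to++&\sin(u+\beta)\sin(u+2\beta),\quad&+-\to+-&\sin u\sin(u-\beta),\\
+0\to+0&\sin u\sin(u+\beta),&+-\to00&\sin2\beta\sin u,\\
+0\to0+&\sin2\beta\sin(u+\beta),&+-\to-+&\sin\beta\sin2\beta,
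\end{array}$$
and $\sin u\sin(u+\beta)+\sin\beta\sin2\beta$ for $00\to00$. For $\beta=\pi/4$ and $u=3\theta/4$, these are exactly our weights at $\nu=3/4$, where the turning factors equal one. (The weight of $+-\to-+$ is the sum of the two weights with two arcs.)

The invariant subspace contains non-negative vectors of our sector, so it contains the Perron vector. By (\ref{fusion}) at $u=3\pi/8$, this vector is a positive eigenvector of the non-negative matrix $T$. Its eigenvalue is thus the spectral radius. Inserting $\lambda$ in (\ref{fusion}) gives (\ref{EV}) with $y_l=3X_l/4$. Finally, $\varphi_{\pi/2}=0$ and $\vartheta_{2\pi/3}=0$, so that (\ref{six}) becomes (\ref{logBE}). \qed

\medbreak
To leave the point $\nu=3/4$, we must know that the vector (\ref{vector}) is not identically zero. The solution of Lemma \ref{anchor} extends to a holomorphic branch of solutions of (\ref{BE}), for $(\nu,\psi_1,\dots,\psi_N,\tau)$ near $(3/4,0,\dots,0,1)$.

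\begin{lemma}\label{nonzero}
On this branch, (\ref{EV}) is an eigenvalue of $T_\tau$.
\end{lemma}

\noindent{\bf Proof.}
Since $\det(T_\tau-\Lambda)$ is holomorphic, it suffices to show that $\Psi$ does not vanish identically on the part of the branch where $\nu=3/4$. There, put $z_l=e^{3X_l/2}$, $w_j=e^{3i\psi_j/2}$ and $P(z)=\prod_j(z-iw_j)$. We have $e_{\pi/3}(X_l-i\psi_j)=i(z_l-iw_j)/(z_l+iw_j)$, so that (\ref{BE}) takes the form
\begin{equation}\label{linear}
P(z_l)=\tau\,c_l(z_1,\dots,z_M)\,P(-z_l),\qquad l=1,\dots,M,
\end{equation}
with non-zero rational functions $c_l$.

We regard (\ref{linear}) as $M$ affine conditions on the monic polynomial $P$. Let $\mathcal Y$ be the set of solutions $(z,\tau,P)$ at which the linear parts of these conditions are independent. It is an affine bundle over a Zariski open set of $(z,\tau)$, hence a connected complex manifold of dimension $N+1$. The derivatives of $\log(P(z_l)/P(-z_l))$ with respect to $\log w_j$ are $-2iz_lw_j/(z_l^2+w_j^2)$. By Cauchy's determinant formula, independence holds when the $z_l^2$ are distinct and the $w_j^2$ are distinct. So the generic points of our branch fill an open subset of $\mathcal Y$.

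We exhibit another open subset. Take generic small $\psi_j$. For large $\tau$, the implicit function theorem gives solutions with $z_l\to-iw_l$ as $\tau\to\infty$, and they belong to $\mathcal Y$. All the factors (\ref{factor}) tend to zero, so that $\Psi$ tends to $\mathsf B(X_1)\cdots\mathsf B(X_M)\Omega$. When the $\psi_j$ then tend to zero, all angles in these operators tend to $2\pi/3$, where the weights are non-negative. The limit is not zero: the configuration in which each row takes the rightmost remaining strand out to the right has positive weight.

This conclusion does not depend on the ordering of the $w_j$ or on the choice of logarithms. Indeed, another logarithm only changes the sign of the one-arc weights in a row or in a column, and therefore only the signs of coordinates of $\mathsf B(X_1)\cdots\mathsf B(X_M)\Omega$. If $\Psi$ vanished on our branch, analytic continuation along a generic path in $\mathcal Y$ would thus give a contradiction. \qed

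\section{Cylinders: Asymptotics}\label{s5}

From now on $k=dN$, and $\psi_j=\psi$ for $pN$ indices and $\psi_j=-\psi$ for the others. We follow the \emph{path} on which $\nu$ first decreases from $3/4$ to $3/8$ with $\psi=0$, and $\psi$ then increases from $0$ to $\pi/6$. Along the path, we write $\zeta=pe^{i\psi}+(1-p)e^{-i\psi}$. All roots will lie in the strip
$$\mathcal S=\{|\im X|<\pi/6\}.$$
The functions $F(X)$ and $\Theta(X-Y)$ are holomorphic for $X,Y\in\mathcal S$.

\subsection{The kernels}

Let $K=\Theta'$ and $g=1-2\nu/3$. The Fourier transform of $\vartheta_c'$ at $t$ is $\sinh((\frac\pi{2\nu}-c)t)/\sinh(\frac{\pi t}{2\nu})$. It follows that $\int K=g-1$, that $\int\vartheta_{\pi/3}'=g$, and that
\begin{equation}\label{rho}
\vartheta'_{\pi/3}=\rho+K*\rho,\qquad
\rho(X)=\frac A2\Big(\frac1{2\cosh X-1}+\frac1{2\cosh X+1}\Big),
\end{equation}
where $A=\sqrt3/\pi$. Indeed, $\rho$ has the transform $1/(2\cosh(\pi t/3)-1)$. Note that $\re\rho>0$ when $|\im X|<\pi/3$. We put
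$$\varrho_0(X)=p\rho(X-i\psi)+(1-p)\rho(X+i\psi).$$
Then $F'=\varrho_0+K*\varrho_0$ in $\mathcal S$, and $\varrho_0(X)\sim A\zeta e^{-X}$ as $\re X\to+\infty$.

Let $\chi=\pi\nu/3$. On the real line, $K(X)$ has the sign of $(2\cos2\chi-1)\cosh(2\nu X)-1$. For $\nu\ge1/2$, we thus have $K<0$ and $\|K\|_1=2\nu/3\le1/2$. For $\nu<1/2$, the kernel changes sign once on $\R_+$, so that $\|K\|_1=4\max|\Theta|-2\chi/\pi$. Maximizing $\arctan(t\cot\chi)-\arctan(t\cot2\chi)$ over $t>0$, we find that
$$\|K\|_1\le\frac4\pi\arcsin\frac1{1+2\cos2\chi}-\frac{2\chi}\pi\le\frac13 .$$
For the last step, note that the arcsine has derivative larger than $1/2$ for $\chi\in[\pi/8,\pi/6]$, and that equality holds at $\pi/6$.

For $\nu\le1/2$, we can therefore define $G=K-K*K+K*K*K-\cdots$. It is real and even, and
\begin{equation}\label{G}
\|G\|_1\le\frac12,\qquad 1-\int G=\frac1g .
\end{equation}
The relation $G=K-K*G$ extends it to $|\im X|<\pi/3$. Both $G$ and $G'$ are bounded and integrable on horizontal lines, uniformly in closed substrips.

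Let $u\in L^1\cap L^\infty(\R_+)$ be the solution of
$$u(y)=e^{-y}+\int_0^\infty G(y-y')u(y')\,dy',$$
and let $c=\int_0^\infty u$. We claim that
\begin{equation}\label{virial}
\int_0^\infty e^{-y}u(y)\,dy=\frac{c^2}{2g}\qquad\hbox{and}\qquad c>0 .
\end{equation}
Let $\Gamma$ be the odd primitive of $G$. Integrating the equation from $y$ to infinity gives
$$\int_y^\infty u=e^{-y}+\frac c2\int G-\int_0^\infty\Gamma(y-y')u(y')\,dy'.$$
Multiply by $u(y)$ and integrate. The left side becomes $c^2/2$, and the last term vanishes by antisymmetry. This proves the identity. Its left side equals $\int(u-G*u)u\ge\|u\|_2^2/2$, so $c\ne0$. Finally $c\ge0$, because $\|u-e^{-y}\|_1\le1$.

\subsection{The curve of roots}

Let $I=[-(1-d)/2,(1-d)/2]$. The continuous version of (\ref{logBE}) is
\begin{equation}\label{cont}
F(\xi(t))-\int_I\Theta(\xi(t)-\xi(t'))\,dt'=t\qquad(t\in I).
\end{equation}

\begin{lemma}\label{curve}
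For small $d$, there is a family of continuous solutions $\xi:I\to\mathcal S$ of (\ref{cont}) that depends continuously on the point of the path and is real at its starting point. The linearization of (\ref{cont}) at each of them is invertible on $C(I)$.
\end{lemma}

\noindent{\bf Proof.}
We will find a point $B\in\mathcal S$ and a density $\varrho$ such that the function
$$J(X)=F(X)-\int_{-\bar B}^B\Theta(X-Y)\varrho(Y)\,dY$$
satisfies $J'=\varrho$. We will also find a curve from $-\bar B$ to $B$ in $\mathcal S$, on which $\varrho\ne0$, that $J$ maps bijectively onto $I$. Moving the integration to this curve then shows that $\xi=J^{-1}$ solves (\ref{cont}).

\medbreak
\emph{The case $\nu\ge1/2$.} For real $B>0$, the equation $\varrho=F'-K*(\varrho1_{[-B,B]})$ is solved by a Neumann series with positive terms. The mass $\int_{-B}^B\varrho$ increases continuously and strictly from $0$ to $1$. We take the unique $B$ for which it is $1-d$, and the curve is $[-B,B]$.

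\medbreak
\emph{The case $\nu\le1/2$: the endpoints.} All estimates below are uniform along the path. Take $B$ with large real part and with imaginary part close to $\arg\zeta$. Note that $\arg\zeta$ stays in a compact subset of $(-\pi/6,\pi/6)$. Let $\cL$ be the horizontal line through $B$. Write $\cL_{\rm in}=[-\bar B,B]$ and $\cL_{\rm out}=\cL\setminus\cL_{\rm in}$. By (\ref{G}), the equation
\begin{equation}\label{dressed}
\varrho(X)=\varrho_0(X)+\int_{\cL_{\rm out}}G(X-Y)\varrho(Y)\,dY
\end{equation}
has a unique bounded integrable solution on $\cL_{\rm out}$. The right side extends it holomorphically to $\mathcal S$, and $\varrho(-\bar X)=\overline{\varrho(X)}$. Adding to (\ref{dressed}) its convolution with $K$, we get
\begin{equation}\label{undressed}
\varrho+K*(\varrho1_{\cL_{\rm in}})=F',
\end{equation}
which means that $J'=\varrho$.

As $\re B\to\infty$, the interaction between the two halves of $\cL_{\rm out}$ tends to zero in operator norm. Hence
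\begin{equation}\label{tail}
\varrho(B+y)=A\zeta e^{-B}(u(y)+o(1))\quad\hbox{in }L^1\cap L^\infty(\R_+).
\end{equation}
The first derivatives of the error term with respect to $\re B$ and $\im B$ also tend to zero, because $G'$ is integrable. So
$$U(B):=\int_0^\infty\varrho(B+y)\,dy=A\zeta e^{-B}(c+o(1))$$
in the $C^1$ sense. For small $d$, the equation $U(B)=gd/2$ therefore has a unique solution with
\begin{equation}\label{B}
A\zeta e^{-B}=(1+o(1))\,\frac{gd}{2c}.
\end{equation}
It depends continuously on the parameters, and it is real when $\psi=0$. We fix this value of $B$. Integrating (\ref{dressed}) over $\cL$ gives $\int_{\cL_{\rm in}}\varrho=1-2U(B)/g=1-d$. Consequently
$$J(B)=J(+\infty)-U(B)=\frac g2-\frac{(g-1)(1-d)}2-\frac{gd}2=\frac{1-d}2 ,$$
and $J(-\bar B)=-(1-d)/2$ by symmetry. At $\nu=1/2$, we recover the $B$ and $\varrho$ of the previous case, by uniqueness.

\medbreak
\emph{The case $\nu\le1/2$: the curve.} We show that a component of $\{\im J=0\}$ is a graph from $-\bar B$ to $B$ on which $\re\varrho>0$. Then $J$ increases strictly along it, as required.

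Put $a(X)=A|\zeta|e^{-\re X}$. We first look at the region $R\le\re X\le\re B$, where $o(1)$ refers to $R\to\infty$ and $d\to0$. By (\ref{G}), $|\varrho|\le(2+o(1))a(B)$ on $\cL_{\rm out}$. For $X\in\cL$ in our region, the right half of $\cL_{\rm out}$ carries at most half of the mass of $|G(X-\cdot)|$, and the left half carries $o(1)$. Therefore
$$|\varrho(X)-\varrho_0(X)|\le(1/2+o(1))\,a(B),\qquad\varrho_0(X)=(1+o(1))\,a(X).$$
Since $a(X)\ge a(B)$ and $G'$ is integrable, there is a fixed $\eta>0$ such that $\re\varrho\ge a(X)/4$ within vertical distance $\eta$ of $\cL$. On $\cL$ itself, (\ref{dressed}), (\ref{tail}) and (\ref{B}) show that $\im\varrho=o(a(X))$, because $G$ and $u$ are real. Since $J(B)$ is real, we get $\im J=o(a(X))$ on $\cL$. The vertical derivative of $\im J$ is $\re\varrho$. For a large fixed $R$ and small $d$, the function $\im J$ thus has exactly one zero on each vertical segment of half-length $\eta$ centered on $\cL$ in our region. The left side is symmetric.

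In the region $|\re X|\le R+1$ of $\mathcal S$, the function $J$ converges locally uniformly, as $d\to0$, to
$$J_0(X)=p\,j(X-i\psi)+(1-p)\,j(X+i\psi),\qquad j(X)=\int_0^X\rho .$$
Since $\re\rho>0$, the function $\im j$ increases strictly in the vertical direction, and it vanishes on $\R$. On the line $\im X=\pi/6-\eta'$, the first term of $\im J_0$ is at least $-C\eta'$, and the second is bounded below by a positive constant. So $\im J_0>0$ there if $\eta'$ is small. Similarly $\im J_0<0$ on the opposite line, and $\re J_0'>0$ in between. The same holds for $J$ when $d$ is small, which gives exactly one zero on each vertical segment. By uniqueness, the three graphs agree where they overlap. The resulting curve depends continuously on the parameters.

\medbreak
\emph{The linearization.} In all cases, it is the operator
$$\dot\xi\ \longmapsto\ \varrho(\xi(t))\,\dot\xi(t)+\int_IK(\xi(t)-\xi(t'))\,\dot\xi(t')\,dt' ,$$
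which is the sum of an invertible and a compact operator. If $\dot\xi$ is in its kernel, then $v=\varrho\dot\xi$, seen as a function on the curve, satisfies $v(X)=-\int K(X-Y)v(Y)\,dY$. This formula extends $v$ holomorphically to $\mathcal S$, so the integration can be moved to the segment $[-\bar B,B]$. As $\|K\|_1<1$, we get $v=0$. \qed

\subsection{Proof of Proposition \ref{cyl}}

Fix a small $d$. The system (\ref{logBE}) is the discretization of (\ref{cont}) by the midpoint rule. The points $\xi(t_l)$ solve it up to an error $o(1)$ in the supremum norm, uniformly along the path. The Jacobians at these points have uniformly bounded inverses for large $N$. Otherwise we could find unit vectors whose images tend to zero. Their sums against $K$ are equicontinuous and $\varrho$ does not vanish, so a subsequence would converge to a non-zero element of the kernel of a linearization in Lemma \ref{curve}. The second derivatives are uniformly bounded as well.

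By the contraction principle, (\ref{logBE}) has for large $N$ a unique solution in a fixed small ball around $(\xi(t_l))_l$, and
\begin{equation}\label{cond}
\max_l|X_l-\xi(t_l)|\to0 .
\end{equation}
This solution is holomorphic in $(\nu,\psi)$ in a neighborhood of the path. At the starting point it is real by uniqueness, so it is the solution of Lemma \ref{anchor}. By Lemmas \ref{PF}, \ref{anchor} and \ref{nonzero}, the expression (\ref{EV}) coincides near this point with the simple eigenvalue that continues the spectral radius. By Lemma \ref{PF} and analytic continuation, it equals the spectral radius all along the path, except possibly at the final point. By continuity, it does so at the final point too.

At the final point, both values $\psi_j=\pm\pi/6$ occur, so the second line of (\ref{EV}) vanishes. After division by the empty weights, we are left with
$$\Lambda_{N,k}=x^{2N}\exp\Big(\sum_lD(X_l)\Big),$$
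where
$$D(X)=\log\frac{\sn{\frac\pi2+iX}\sn{\frac\pi2-iX}}{\sn{\frac\pi6+iX}\sn{\frac\pi6-iX}}=2\pi\int_{-\pi/6}^{\pi/6}\vartheta'_{\pi/3}(X+iy)\,dy .$$
By (\ref{cond}), $N^{-1}\log\Lambda_{N,k}$ converges to $2\log x+\int_{\cL_{\rm in}}D\varrho$. So $f(d)$ exists.

By (\ref{rho}), $D=E+K*E$, where
$$E(X)=2\pi\int_{-\pi/6}^{\pi/6}\rho(X+iy)\,dy\sim2\pi Ae^{-X}\qquad(\re X\to+\infty).$$
Using (\ref{undressed}) and the evenness of $K$, we obtain
$$\int_{\cL_{\rm in}}D\varrho=\int_{\cL}EF'-\int_{\cL_{\rm out}}E\varrho .$$
The first integral does not depend on $d$, by Cauchy's theorem. For the second, (\ref{tail}), (\ref{B}) and (\ref{virial}) give
$$\int_{\cL_{\rm out}}E\varrho=2\re\Big[\frac{2\pi}\zeta\Big(\frac{gd}{2c}\Big)^2\frac{c^2}{2g}\Big]+o(d^2)=\frac{\pi g}2\,\frac{d^2}{|\zeta|^2}\re\zeta+o(d^2).$$
Here $g=3/4$. Thus $f(d)=f_0+(3\pi/8+o(1))d^2/|\zeta|^2$ for a constant $f_0$, and (\ref{trivial}) shows that $f_0=0$. This proves the proposition, and with it Theorem \ref{T3}. \qed

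\section{General Riemann surfaces}\label{s6}

\subsection{Preparation}

Fix $S$ and a small $\eps$. We will prove Theorem \ref{T1} with an absolute multiple of $\eps$ in place of $\eps$. We first replace the Jenkins--Strebel differential by a bounded one-form $\alpha$, defined up to sign.

Suppose that $S$ is planar. For the upper bound, we approximate it from the outside by a domain $S'$ with analytic boundary and the same topology. For the lower bound, we approximate it from the inside. By the kernel theorem for finitely connected domains \cite[Chapter V]{Go}, the circle domains that uniformize $S'$ converge to the one that uniformizes $S$. So we may assume that the inclusion is homotopic to a $(1+\eps)$-quasiconformal homeomorphism. All extremal lengths in $S$ and $S'$ then agree up to a factor $1+\eps$. We put $\alpha=\sqrt q$, where $q$ is the differential of $\gamma$ in $S'$.

If $S$ is closed, we take $S'=S$. Now $\sqrt q$ may be unbounded for the flat metric near a cone point. If the cone angle is $2\pi b$ and $w$ is a conformal coordinate, consider the map $w\mapsto w|w/\eps'|^{b-1}$ on the disc $|w|\le\eps'$. Do this at each cone point, extend by the identity, and let $\alpha$ be the pull-back of $\sqrt q$. We pull back the cylinder as well. The form $\alpha$ is bounded for the flat metric. The dilatation of the map does not depend on $\eps'$, and the $|q|$-area of the discs tends to zero with $\eps'$, uniformly in $\gamma$.

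In both cases, we obtain a constant $C_0=C_0(S,\eps)$ such that for all $\gamma$,
\begin{equation}\label{alpha}
|\alpha|\le C_0,\qquad\int_{S'}|\re\alpha|^2\le1+\eps,\qquad\int_{S'}|\im\alpha|^2\le1+\eps .
\end{equation}
Moreover, (\ref{width}) holds for $\alpha$, with $\ell=\sqrt{\Ext_{S'}(\gamma)}$. We identify real one-forms with vector fields. Choose $r_0\le1/(100C_0)$ so small that Theorem \ref{T3} and (\ref{pressure}) hold with relative error $\eps$ for arguments of size at most $10C_0r_0$.

Let $\gamma_\delta$ be as in Theorem \ref{T1}. It is enough to argue along subsequences. We may thus assume that $\delta\ell_\delta\to r'$ with $|r'/r-1|\le\eps$, and that the differentials converge. Then $\alpha_\delta$ converges uniformly, up to sign, to a form $\alpha$ that is continuous and non-zero outside a closed set of area zero. Below, $\eta$ tends to zero after $\delta$, with $r$ fixed, and the constants in front of $\eta$ may depend on $C_0$.

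\subsection{The upper bound}

Cover $S'$, up to an area $\eta$, by finitely many disjoint rhombi $R$ with sides in the lattice directions. Take them so small that on each of them, $\pm\re\alpha$ is within $\eta$ of a constant vector $v_R$, and that $\sum_R|R||v_R|^2\le1+2\eps$. We round them to boxes of the lattice of mesh $\delta$.

A lattice loop in the class $\gamma_\delta$ meets each box in disjoint walks. Replacing each of them by its chord does not change the homotopy class in $S'$. The loop has length at most $C/\delta$, and its part outside the boxes has length at most $C\eta/\delta$. Hence (\ref{width}) gives
$$\sum_R\ \sum_{{\rm chords}\ c\ {\rm in}\ R}|v_R\cdot c|\ \ge\ \ell_\delta-C\eta/\delta .$$
Orient each walk so that $v_R\cdot c\ge0$. This defines a family in each box. By Stokes' formula, the sum of its chords is $\delta\int\nabla h$ rotated by a right angle, where the integral is computed in lattice units. There are therefore vectors $v_R^\perp$, with $|v_R^\perp|=|v_R|$, such that for small $\delta$,
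$$\sum_R\int v_R^\perp\cdot\nabla h\ \ge\ \delta^{-2}(r'-C\eta).$$
We use the exponential Markov inequality with parameter $t$, and we sum independently over the families in the boxes and over the states of the remaining triangles. Lemma \ref{upper} yields
$$\limsup_{\delta\to0}\delta^2\log\mu_S^\delta(\gamma_\delta)\le-tr'+\sum_R|R|\,\Pi(tv_R^\perp)+C\eta .$$
Take $t=3\pi r'/4$, apply (\ref{pressure}), and let $\eta\to0$. The upper limit is at most $-(3\pi/8)(1-O(\eps))r^2$.

\subsection{The lower bound}

Let $y\in(0,1)$ be the vertical coordinate of the cylinder of $\gamma_\delta$, divided by its height. Away from the zeros of $\alpha_\delta$, it continues locally to a function $Y$ with $dY=\pm\ell_\delta\im\alpha_\delta$. This function is defined up to sign and up to adding an integer, and the core curve is $\{Y\in\Z+1/2\}$. By our choice of $r_0$, we have $\delta|\nabla Y|\le1/8$.

Our reference configuration consists of the lattice interfaces, in the middle half of the cylinder, between the vertices where $y\le1/2$ and those where $y>1/2$. Locally, these are the level lines of $[Y]$. They separate the two ends of the cylinder, so one of them is a loop in the class $\gamma_\delta$.

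Cover $S'$, up to an area $\eta$, by small disjoint closed squares $Q$ on which $\alpha$ is continuous and non-zero. We take them so small that $\pm r'\im\alpha$ is within $\eta/4$ of one of its values $s_Q$, and that $\sum|Q||s_Q|^2\le(1+2\eps)r'^2$. At most one of the three lattice directions is orthogonal to a given non-zero vector. We may therefore also require that $\im\alpha$ does not vanish on two of these directions anywhere in $Q$. In $Q$, we use boxes whose sides have these two directions. Theorem \ref{T3} holds for each orientation of the boxes, by the symmetry of the lattice.

Now insert families as in Lemma \ref{lower}. For small $\delta$, the function $[Y]$ is monotone along each of the two halves of $\partial R^+$ that join a suitable pair of opposite corners. Each half-integer level has therefore zero or two endpoints on $\partial R^+$. Consequently, all height functions with these boundary values join the endpoints in the same way, and the modified configuration still contains a loop in the class $\gamma_\delta$. We keep one such loop and erase the others. Lemma \ref{lower} and Theorem \ref{T3} give
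$$\liminf_{\delta\to0}\delta^2\log\mu_S^\delta(\gamma_\delta)\ge-\sum_Q|Q|\sigma(s_Q)-C\eta\ge-\frac{3\pi}8(1+O(\eps))r^2-C\eta .$$
Letting $\eta\to0$ completes the proof of Theorem \ref{T1}. \qed

\subsection{Recovering the conformal structure}

\noindent{\bf Proof of Corollary \ref{C2}.}
Conformal maps preserve extremal length, so the first statement follows from Theorem \ref{T1}.

Suppose that $\Phi$ is not homotopic to a conformal map. Kerckhoff \cite{Ke} proved that the supremum over $\gamma$ of $\Ext_{S'}(\Phi(\gamma))/\Ext_S(\gamma)$ is the least quasiconformal dilatation in the homotopy class of $\Phi$, which is here larger than one. He also proved that this ratio extends continuously to the sphere of projective measured foliations, in which the simple classes are dense. We can therefore find distinct classes $\gamma_n$ along which the ratio converges to a finite limit larger than one. Their extremal lengths tend to infinity. Given $r>0$, take $1/\delta_n=\lceil\sqrt{\Ext_S(\gamma_n)}/r\rceil$. For small $r$, Theorem \ref{T1} applies to both surfaces, and shows that the ratio of the logarithms of the masses stays away from one. \qed

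\end{document}
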